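\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\def\af{\mathfrak{a}}
\def\cf{\mathfrak{c}}
\def\ef{\mathfrak{e}}
\def\gf{\mathfrak{g}}
\def\hf{\mathfrak{h}}
\def\jf{\mathfrak{j}}
\def\lf{\mathfrak{l}}
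\def\mf{\mathfrak{m}}
\def\nf{\mathfrak{n}}
\def\pf{\mathfrak{p}}
\def\qf{\mathfrak{q}}
\def\sfr{\mathfrak{s}}
\def\uf{\mathfrak{u}}
\def\wf{\mathfrak{w}}
\def\ub{\overline{\mathfrak{u}}}
\def\qb{\overline{\mathfrak{q}}}

\begin{document}

\title[A local-to-global principle]
{A local-to-global principle for real spherical subalgebras and reductive group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hf$ be a subalgebra of a real semisimple Lie algebra which has an open
orbit on the flag manifold. We show that $\hf$ is determined, up to conjugacy,
by its localizations at pairs of nodes of the Dynkin diagram, and that every
compatible family of localizations at triples of nodes comes from such a
subalgebra. The same holds for birational actions of reductive groups of
arbitrary complexity, over any field of characteristic zero.
The numbers two and three are best possible.
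\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected real semisimple Lie group and $P=MAN$ a minimal parabolic
subgroup. A subalgebra $\hf\subset\gf$ is \emph{real spherical} if its analytic
subgroup has an open orbit on $G/P$. After conjugation this means $\hf+\pf=\gf$.
Kr\"otz and Schlichtkrull \cite{KS} proved Matsuki's conjecture \cite{Mat} that
there are then only finitely many orbits, by passing to Levi subgroups of real
rank one. They also pointed out that no classification of these subalgebras was
known. We shall see that the classification, too, is governed by small Levi
subalgebras.

The local structure theorem \cite{KKS} attaches to $\hf$ a parabolic subgroup
$Q=LU\supset P$, with $L\supset A$, such that after conjugation by $U$
\begin{equation}\label{position}
\hf+\qf=\gf,\qquad \lf_n\subset\sfr:=\hf\cap\qf\subset\lf .
\end{equation}
Here $\lf_n$ is the sum of the non-compact simple ideals of $\lf$. The pair
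$(\qf,\sfr)$ is an elementary invariant, and every pair with
$\lf_n\subset\sfr\subset\lf$ occurs. The problem is to find all $\hf$ belonging
to a given pair.

Let $\Delta$ be the set of simple restricted roots which are not roots of $\lf$.
We call its elements \emph{nodes}. For $J\subset\Delta$ let $Q_J=L_JU^J\supset Q$
be the parabolic subgroup obtained by adjoining $J$ to the simple roots of $L$,
and put $U_J=U\cap L_J$. The \emph{localization} of $\hf$ at $J$ is the real
spherical subalgebra
$$\hf_J:=(\hf+\uf^J)\cap\lf_J$$
of $\lf_J$. Let $\Mc_J(\sfr)$ be the set of $U_J$-conjugacy classes of subalgebras
of $\lf_J$ which, together with $\qf\cap\lf_J$, span $\lf_J$, and which meet
$\qf\cap\lf_J$ in $\sfr$. The set to be determined is
$\Mc(\sfr):=\Mc_\Delta(\sfr)$. Localization defines maps
$\Mc_J(\sfr)\to\Mc_I(\sfr)$ for $I\subset J$.

\begin{theorem}\label{main}
Let $\lf_n\subset\sfr\subset\lf$.
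\begin{enumerate}
\item {\rm(Uniqueness)} The map $\Mc(\sfr)\to\prod_{|J|\le2}\Mc_J(\sfr)$ is injective.
\item {\rm(Existence)} The map $\Mc(\sfr)\to\varprojlim_{|J|\le3}\Mc_J(\sfr)$ is
bijective. That is, every compatible family of localizations at three or fewer
nodes comes from a real spherical subalgebra of $\gf$.
\item A subalgebra satisfying \eqref{position} is algebraic if and only if its
localizations at single nodes are.
\end{enumerate}
\end{theorem}

Neither bound can be lowered (Section \ref{example}). If $Q=P$, the theorem
reduces the classification for all $G$ to Levi subalgebras of semisimple real
rank at most three. For $\mathfrak{sl}(n,\mathbb H)$, for instance, nothing larger
than $\mathfrak{sl}(4,\mathbb H)$ has to be examined, apart from factors which
lie in $\mf+\af$. The proof also produces equations. Let $\qb=\lf+\ub$ be the
parabolic subalgebra opposite to $\qf$.

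\begin{theorem}\label{main2}
The set $\Mc(\sfr)$ is in bijection with a real algebraic subset of
$H^1(\ub,\gf/(\sfr+\ub))^{\sfr}$. This space has coordinates each of which belongs
to a set of at most two nodes. Each of the defining equations involves only the
coordinates belonging to a set of at most three nodes.
\end{theorem}

These theorems do not include a table of the local pieces, and we do not give one.
For one node and $Q=P$ the pieces are analyzed in \cite{KS}. Already there they
depend on continuous parameters, as one sees from the subspaces of constant
K\"ahler angle in \cite{BB}.

Sphericity turns out to be inessential. Let $k$ be a field of characteristic
zero, $G$ a connected reductive $k$-group, $Q=LU$ a parabolic $k$-subgroup and
$Y$ a geometrically irreducible $L$-variety. Then $Q$ acts on $U\times Y$ by
$ul\cdot(u',y)=(ulu'l^{-1},ly)$. Let $\Mc_J(Y)$ be the set of birational actions
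of $L_J$ on $U_J\times Y$ which extend this action of $Q\cap L_J$. We identify
two of them if they are conjugate by a birational automorphism over $Y$ which
commutes with $Q\cap L_J$. Localization is now the passage to the rational
quotient by $U^J$.

\begin{theorem}\label{main3}
Assume that the stabilizers in $L$ of general points of $Y$ are reductive. Then
the map $\Mc_\Delta(Y)\to\prod_{|J|\le2}\Mc_J(Y)$ is injective, and the map
$\Mc_\Delta(Y)\to\varprojlim_{|J|\le3}\Mc_J(Y)$ is bijective.
\end{theorem}

By the generic structure theorem \cite[Section 4]{KK}, every geometrically
irreducible $G$-variety with dense $k$-points is birationally of the form
$U\times Y$. Here $Y$ is affine with closed $L$-orbits, so that the stabilizers
are reductive, and the isotropic simple factors of $L$ act trivially. Thus
Theorem \ref{main3} applies to all these varieties, whatever their complexity.

\begin{corollary}\label{affine}
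Let $X$ and $X'$ be affine $G$-varieties, both $Q$-equivariantly birational to
$U\times Y$ with $Y$ as above. Assume that this identifies $k[X]^U$ with
$k[X']^U$, and that the identification extends to an isomorphism of
$L_J$-algebras $k[X]^{U^J}\simeq k[X']^{U^J}$ whenever $|J|\le2$.
Then $X$ and $X'$ are isomorphic $G$-varieties.
\end{corollary}

For complex $G$ the spherical subgroups are classified by the combinatorial data
of Luna \cite{Luna}. Uniqueness is due to Losev \cite{Losev}, and existence was
completed, through a case-by-case analysis, by Bravi and Pezzini \cite{BP}. In
that case a form of locality is visible in Luna's axioms. Real forms of complex
spherical spaces are treated in \cite{BG}, and the \emph{reductive} real spherical
subalgebras were listed by Knop, Kr\"otz, Pecher and Schlichtkrull \cite{KKPS}.
In general the complexification of a real spherical subalgebra is not spherical.
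We know of no earlier uniqueness or existence theorem which covers all real
spherical subalgebras, or all actions of positive complexity.

Several ingredients are borrowed. Localization at simple roots appears in
\cite{Mat,KS,Luna,Knop}, and the description of $\hf$ as a graph goes back to
Brion \cite{Brion}. Spherical varieties have been studied as deformations of
horospherical ones by Alexeev and Brion \cite{AB}, by Cupit-Foutou \cite{CF}, who
uses the cohomology of isotropy algebras, and by Avdeev and Cupit-Foutou
\cite{ACF}. The obstruction calculus is that of Nijenhuis and Richardson
\cite{NR}, and the shape of the statements is modeled on the Curtis--Tits theorem.

The proof has two steps. We first regard $\hf$ as a deformation of $\sfr+\ub$,
and grade the deformation complex by the weights of the split center of $\lf$.
The key observation, derived from Kostant's theorem, is that a weight of its
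$i$-th cohomology involves at most $i+1$ nodes. In the second step we solve the
deformation equation weight by weight. For Theorem \ref{main3} one must in
addition integrate a Lie algebra of rational vector fields, and we show that this
can be tested one node at a time.

\section{Spherical subalgebras as graphs}\label{graphs}

Let $\af_L$ be the intersection of $\af$ with the center of $\lf$. The nodes
restrict to linearly independent forms on $\af_L$. Put
$\Gamma=\mathbb N_0[\Delta]$ and $\Gamma_J=\mathbb N_0[J]$, and write $\nu<\mu$ if
$0\ne\mu-\nu\in\Gamma$. The weight spaces of $\af_L$ in $\gf$ are $\lf$, of weight
zero, and $\uf_\mu$, $\ub_{-\mu}$ with $0\neq\mu\in\Gamma$. The weights in
$\Gamma_J$ and their negatives make up $\lf_J=\ub_J+\lf+\uf_J$. For an integral
combination $\mu=\sum n_\alpha\alpha$ of nodes we set
$$|\mu|:=\#\{\alpha\in\Delta\mid n_\alpha>0\}.$$
Algebraicity of subalgebras refers to the adjoint group.

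\begin{lemma}\label{lst}
Every subalgebra with $\hf+\pf=\gf$ is $U$-conjugate to one which satisfies
\eqref{position}, for some $Q\supset P$. Conversely, \eqref{position} implies
$\hf+\pf=\gf$. Every subalgebra $\sfr$ with $\lf_n\subset\sfr\subset\lf$ is
reductive in $\gf$.
\end{lemma}

\begin{proof}
For algebraic $\hf$ the first assertion is the local structure theorem \cite{KKS},
together with the fact that the Levi subgroups of $Q$ are conjugate by $U$.
In general we apply this to the algebraic hull $\jf$ of $\hf$. Then
$\hf\cap\qf\subset\jf\cap\qf\subset\lf$, and
$\lf_n\subset[\jf,\jf]=[\hf,\hf]$ by \cite[\S7]{Borel}. The converse follows from
$\qf=\lf_n+\pf$. Finally, $\sfr$ is the direct sum of $\lf_n$ and a subalgebra of
$\mf+\af$. The latter is reductive and consists of semisimple elements of $\gf$.
\end{proof}

\begin{rmk}
The image of $\hf\cap\nf=\lf\cap\nf$ in $\nf/[\nf,\nf]$ is $P$-stable and determines
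$Q$. Since $P=MAU(N\cap L)$ and $N\cap L$ normalizes $\hf$, the $P$-conjugacy
classes of subalgebras with $\hf+\pf=\gf$ are the $MA$-orbits in the disjoint
union of the sets $\Mc(\sfr)$, taken over all pairs $(\qf,\sfr)$. A $G$-conjugacy
class of real spherical subalgebras accounts for only finitely many of them,
since there are finitely many open orbits.
\end{rmk}

Fix $\sfr$ and put $\hf_0=\sfr+\ub$. Choose an $\sfr$-stable complement $\cf$ of
$\sfr$ in $\lf$, and identify $\gf/\hf_0$ with $\wf:=\cf+\uf$. Let
$$C^n=\Hom_\sfr(\Lambda^n\ub,\gf/\hf_0),$$
with the Chevalley--Eilenberg differential $d$ of $\ub$. As $\af_L$ centralizes
$\sfr$, this complex is graded: $C^n=\bigoplus_{\mu\in\Gamma}C^n_\mu$. We have
$C^1_0=0$, and $C^0_+:=\bigoplus_{\mu\ne0}C^0_\mu$ is the centralizer $\uf^\sfr$ of
$\sfr$ in $\uf$. The components of a cochain $T$ are denoted by $T_\mu$, and
$$T^J:=\sum_{\mu\in\Gamma_J}T_\mu$$
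is called its \emph{truncation} to $J$.

The $\sfr$-stable subspaces of $\gf$ which satisfy \eqref{position} are exactly
the graphs
$$\hf_T=\sfr+\{X+TX\mid X\in\ub\},\qquad T\in C^1 .$$
If $u\in U$ carries one graph to another, then it normalizes $\sfr$, and
$\Ad(u)S-S\in\sfr\cap\uf=0$ for $S\in\sfr$. Hence $U$-conjugacy of graphs is the
same as conjugacy by $\exp C^0_+$. We write $\Ad(\exp Z)\hf_T=\hf_{e^ZT}$.

Extend $T$ to an endomorphism of $\gf$ which vanishes on $\sfr+\wf$. Then $T^2=0$,
the map $1+T$ carries $\hf_0$ to $\hf_T$, and
$$[X,X']_T:=(1-T)[(1+T)X,(1+T)X']$$
is a Lie bracket on $\gf$. Since $T$ kills $\sfr$ and commutes with $\ad\sfr$, we
have $[S,X]_T=[S,X]$ for $S\in\sfr$. Define the \emph{curvature} $R(T)\in C^2$ by
$$R(T)(X,X')=[X,X']_T \bmod \hf_0\qquad(X,X'\in\ub).$$
Then $\hf_T$ is a subalgebra if and only if $R(T)=0$, in which case we call $T$
\emph{flat}. Thus $\Mc(\sfr)$ is the set of $\exp C^0_+$-orbits of flat elements.

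\begin{lemma}\label{truncation}
The complex attached to $(\lf_J,\sfr)$ is $\bigoplus_{\mu\in\Gamma_J}C_\mu$.
Truncation to $J$ is compatible with curvature and with the group actions, and the
localization of $\hf_T$ at $J$ is the graph of $T^J$.
\end{lemma}

\begin{proof}
A cochain which sends arguments of weights $-\nu_1,\dots,-\nu_n$ to the weight
$\nu_0$ has weight $\nu_0+\dots+\nu_n$. All $\nu_i$ lie in $\Gamma$, so the sum lies
in $\Gamma_J$ if and only if each of them does. This gives the first assertion.
The intersection $\hf_T\cap\qf_J$ is spanned by $\sfr$ and the elements $X+TX$ with
$X\in\ub_J$, and the projection $\qf_J\to\lf_J$ sends $TX$ to $T^JX$. The
compatibilities follow because this projection is a homomorphism, equivariant for
$U\to U_J$.
\end{proof}

\section{Some results on cohomology}

In this section $\gf$ is the Lie algebra of a connected reductive group over any
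field of characteristic zero, and $\af$ is that of a maximal split torus. The
notation introduced at the beginning of Section \ref{graphs} remains meaningful.

We use Kostant's theorem \cite{Kostant} in the following form. Assume that the
field is algebraically closed, and fix a Cartan subalgebra of $\lf$ and a positive
system containing the roots of $\uf$. Let $V$ be a finite dimensional simple
$\gf$-module with lowest weight $-\lambda$. Then every simple $\lf$-summand of
$H^i(\ub,V)$ has a lowest weight of the form $\rho-w(\lambda+\rho)$, with $w$ a Weyl
group element of length $i$.

\begin{lemma}\label{support}
Let $\ef\subset\qb$ be a subspace stable under $\af_L+\ub$.
\begin{enumerate}
\item Every weight $\mu$ of $\af_L$ in $H^i(\ub)$ satisfies $|\mu|\le i$.
\item Every weight $\mu$ of $\af_L$ in $H^i(\ub,\gf/\ef)$ satisfies $|\mu|\le i+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
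Extend scalars, and choose a Cartan subalgebra containing $\af$ and a positive
system compatible with $P$. Each absolute simple root restricts on $\af_L$ to zero
or to a node. Let $V$ be the trivial module or a simple ideal of $\gf$, so that
$\lambda$ is a non-negative combination of simple roots. We have
$$\rho-w(\lambda+\rho)=-\lambda+\big((\lambda+\rho)-w(\lambda+\rho)\big).$$
The last term is a combination of the simple roots which occur in a reduced
expression of $w$, and there are at most $i$ of them. The coefficients of all
other simple roots are therefore $\le0$. Hence $|\mu|\le i$ for all weights of
$H^i(\ub)$ and of $H^i(\ub,\gf)$.

The module $\ef$ has a filtration whose quotients are trivial $\ub$-modules with
weights in $-\Gamma$. Subtracting an element of $\Gamma$ does not increase
$|\mu|$. By (1), the weights of $H^{i+1}(\ub,\ef)$ thus satisfy $|\mu|\le i+1$.
Now (2) follows from the exact sequence
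$$H^i(\ub,\gf)\to H^i(\ub,\gf/\ef)\to H^{i+1}(\ub,\ef).\qedhere$$
\end{proof}

\begin{lemma}\label{free}
Let $\mu\neq 0$ and $Z\in\uf_\mu$. If $Z$ commutes with $[\ub_{-\mu},Z]$, then $Z=0$.
\end{lemma}

\begin{proof}
By the Jacobson--Morozov theorem there is $Z'\in\gf$ with $[[Z,Z'],Z]=2Z$. We may
replace $Z'$ by its component of weight $-\mu$, and then the left side vanishes.
\end{proof}

\section{Reduction to three nodes}\label{reduction}

We return to the complex of Section \ref{graphs}.

\begin{lemma}\label{axioms}
Let $T\in C^1$, $Z\in C^0_+$ and $0\ne\mu\in\Gamma$.
\begin{enumerate}
\item[(a)] $R(T)_\mu-dT_\mu$ depends only on the $T_\nu$ with $\nu<\mu$.
\item[(b)] If $R(T)_\nu=0$ for all $\nu<\mu$, then $dR(T)_\mu=0$.
\item[(c)] $(e^ZT)_\mu-T_\mu+dZ_\mu$ depends only on the $T_\nu$ and $Z_\nu$ with
$\nu<\mu$.
\item[(d)] $H^0(C_\mu)=0$. If $|\mu|>2$ then $H^1(C_\mu)=0$, and if $|\mu|>3$ then
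$H^2(C_\mu)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[\cdot,\cdot]_T=\sum_{\nu\in\Gamma}\beta_\nu$, where $\beta_\nu$ raises weights
by $\nu$ and $\beta_0$ is the original bracket. The part of $\beta_\mu(X,X')$ which
is linear in $T$ is
$$[T_\mu X,X']+[X,T_\mu X']-T_\mu[X,X'].$$
Modulo $\hf_0$ this is $dT_\mu(X,X')$. The other terms are products of at least two
components of $T$ whose weights add up to $\mu$. This proves (a).

Under the hypothesis of (b) we have $\beta_\nu(\hf_0,\hf_0)\subset\hf_0$ for all
$\nu<\mu$. Here we use that $\beta_\nu(\sfr,\gf)=0$ for $\nu\ne0$. For
$X_1,X_2,X_3\in\ub$ the Jacobi identity gives
$$\sum_{\rm cyclic}\ \sum_{\nu+\nu'=\mu}\beta_\nu(X_1,\beta_{\nu'}(X_2,X_3))=0 .$$
Modulo $\hf_0$ only the terms with $\nu=0$ or $\nu'=0$ remain, and their sum is
$dR(T)_\mu(X_1,X_2,X_3)$.

For (c), write the restriction of $e^{\ad Z}(1+T)$ to $\hf_0$ as $a+b$, with $a$
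taking values in $\hf_0$ and $b$ in $\wf$. Then $e^ZT=ba^{-1}$. Both $a-1$ and $b$
have only non-zero weights, and up to products of lower components
$b_\mu X=T_\mu X+[Z_\mu,X]\bmod\hf_0$. Since $dZ_\mu(X)=[X,Z_\mu]\bmod\hf_0$,
the assertion follows.

As $\sfr$ is reductive in $\gf$, we have $H^i(C)=H^i(\ub,\gf/\hf_0)^\sfr$. The
statements in (d) about $H^1$ and $H^2$ are thus contained in Lemma \ref{support}.
If $Z\in C^0_\mu$ and $dZ=0$, then $[\ub_{-\mu},Z]\subset\lf\cap\hf_0=\sfr$. This
commutes with $Z$, so $Z=0$ by Lemma \ref{free}.
\end{proof}

For each $\mu\ne0$ choose a complement $N_\mu$ of $dC^0_\mu$ in $C^1_\mu$. We call
$T$ \emph{normal} if $T_\mu\in N_\mu$ for all $\mu$. Truncations of normal elements
are normal.

\begin{lemma}\label{normal}
The group $\exp C^0_+$ acts freely on $C^1$, and each orbit contains exactly one
normal element.
\end{lemma}

\begin{proof}
By (c), the condition $(e^ZT)_\mu\in N_\mu$ prescribes $dZ_\mu$ in terms of $T$ and
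the $Z_\nu$ with $\nu<\mu$. By (d), $d$ is injective on $C^0_\mu$. Hence, by
induction on $\mu$, there is exactly one $Z$ for which $e^ZT$ is normal.
\end{proof}

\begin{proposition}\label{glue}
\begin{enumerate}
\item Let $T,T'$ be flat and normal. If $T_\mu=T'_\mu$ whenever $|\mu|\le2$, then
$T=T'$.
\item For each $J$ with $|J|\le3$ let $T(J)$ be a flat normal element of the
complex attached to $J$, and assume that $T(J)^I=T(I)$ for $I\subset J$. Then there
is a flat normal $T$ with $T^J=T(J)$ for all these $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $\mu$ is minimal with $T_\mu\ne T'_\mu$. By (a), the difference
$T_\mu-T'_\mu$ is a cocycle. Since $|\mu|>2$, it is a coboundary by (d). As it also
lies in $N_\mu$, it is zero, which is a contradiction.

(2) If $|\mu|\le3$, we put $T_\mu=T(J)_\mu$ for any $J$ with $|J|\le 3$ and
$\mu\in\Gamma_J$. This does not depend on $J$. Every $\nu<\mu$ in $\Gamma$ lies in
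$\Gamma_J$ as well. Hence, however the remaining components are chosen, (a) and
Lemma \ref{truncation} give $R(T)_\mu=0$.

The remaining components are defined by induction. Let $|\mu|>3$, and assume that
$T_\nu\in N_\nu$ has been defined and that $R(T)_\nu=0$ for all $\nu<\mu$. By (a)
we have $R(T)_\mu=dT_\mu+r$, where $r$ is already determined. By (b), applied with
$T_\mu=0$, the cochain $r$ is a cocycle, and by (d) it is a coboundary. Since
$dC^1_\mu=dN_\mu$, we can choose $T_\mu\in N_\mu$ with $dT_\mu=-r$. Only finitely
many $C_\mu$ are non-zero, so the process terminates.
\end{proof}

The proofs of Lemma \ref{normal} and Proposition \ref{glue} use nothing but
(a)--(d) and the compatibility of truncation with curvature and with the group
action. In particular they do not require $C$ to be finite dimensional. We shall
apply them once more in Section \ref{actions}.

\begin{rmk}
Let $T$ be flat and normal, and let $\Gamma'$ be the monoid generated by the $\nu$
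with $T_\nu\ne0$ and $|\nu|\le2$. Then all weights of $T$ lie in $\Gamma'$. Indeed,
suppose that $\mu$ is a minimal weight of $T$ outside $\Gamma'$. The non-linear
terms in $R(T)_\mu$ vanish, because they are products of components whose weights
lie in $\Gamma'$ and add up to $\mu$. So $T_\mu$ is a cocycle, and it vanishes as in
the proof of (1). Thus each extremal ray of the cone spanned by the weights of
$T$ involves at most two nodes.
\end{rmk}

\section{Example: products of Lorentzian groups}\label{example}

We show that the bounds in Theorem \ref{main} are sharp. Let $\gf$ be a sum of
copies of $\mathfrak{so}(1,2)\simeq\mathfrak{sl}(2,\R)$, with standard bases
$e_i,h_i,f_i$. Let $\qf=\pf$ be spanned by the $h_i$ and $e_i$, and let
$\sfr=\R(h_1-h_2)$.

For two copies, consider the subalgebras
$$\sfr+\R f_1+\R f_2\qquad\text{and}\qquad \sfr+\R(f_1+e_2)+\R(f_2+e_1).$$
The first is solvable and the second is simple. Nevertheless both localize at the
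$i$-th node to $\sfr+\R f_i$. Hence single nodes do not suffice for uniqueness.

For three copies, choose $\cf\ni h_1$ and define $T\in C^1$ by
$$Tf_1=e_2,\qquad Tf_2=e_1,\qquad Tf_3=h_1 .$$
Here $C^0_+=\R e_3$ and $de_3(f_3)\equiv-h_3$, so the complements $N_\mu$ can be
chosen such that $T$ is normal. The truncations of $T$ to pairs of nodes are flat,
because
$$[f_1+e_2,f_2+e_1]=h_2-h_1,\qquad [f_3+h_1,f_1]=-2f_1,\qquad [f_3+h_1,f_2]=0 .$$
They form a compatible family. Every weight of $C^1$ involves at most two nodes.
By Lemma \ref{normal}, a flat normal element which localizes to this family must
therefore equal $T$. But
$$[f_3+h_1,f_1+e_2]=-2f_1\notin\hf_T .$$
Hence pairs of nodes do not suffice for existence.

\section{Actions of arbitrary complexity}\label{actions}

We now adopt the setting of Theorem \ref{main3}. Put
$$F=k(Y),\qquad E=k(U\times Y),\qquad \Rc=k[U]\otimes F,\qquad\Vc=\Der_k\Rc .$$
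Let $\sfr_F$ be the kernel of the $F$-linear map $F\otimes\lf\to\Der_kF$. It is the
Lie algebra of the stabilizer of the generic point of $Y$.

By an \emph{infinitesimal action} we mean a homomorphism of Lie algebras
$\tau:\gf\to\Der_kE$ which extends the given action of $\qf$. The ring $\Rc$
consists of the elements of $E$ on which $\uf$ acts nilpotently. Since $\uf$ acts
nilpotently on $\gf$, every infinitesimal action preserves $\Rc$, and so takes
values in $\Vc$. A birational action of $G$ is determined by its infinitesimal
action. Localization at $J$ means restriction to $\lf_J$ and to
$\Rc^{U^J}=k[U_J]\otimes F$.

\subsection{The deformation complex}

Let $\overline Q=L\overline U$ act on $Y$ through $L$. The $G$-variety
$G\times_{\overline Q}Y$ contains $U\times Y$ as an open subset. Denote its
infinitesimal action by $\tau_0$, and use it to make $\Vc$ a $\gf$-module. The
relative cochains
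$$C^n=\Hom_\qf(\Lambda^n(\gf/\qf),\Vc)$$
form a differential graded Lie algebra. The infinitesimal actions are the maps
$\tau_0+T$ with $T\in C^1$ and
$$R(T):=dT+\tfrac12[T,T]=0 .$$

Let $\Tc$ be the space of restrictions to $\{1\}\times Y$ of the vector fields in
$\Vc$. The fields $\tau_0(\qb)$ are tangent to $\{1\}\times Y$, so $\Tc$ is a
$\qb$-module. There is an exact sequence of $\qb$-modules
\begin{equation}\label{sequence}
0\to\Der_kF\to\Tc\to F\otimes(\gf/\qb)\to0 ,
\end{equation}
in which $\ub$ acts trivially on $\Der_kF$ and on $F$. The $F$-linear map
$F\otimes\gf\to\Tc$ induced by $\tau_0$ is $\qb$-equivariant, and its restriction to
$F\otimes\uf$ splits \eqref{sequence} as a sequence of $\lf$-modules.

Using $U$-invariant frames we see that $\Vc\simeq k[U]\otimes\Tc$ as a $U$-module.
Hence a $\uf$-equivariant cochain is determined by its values along $\{1\}\times Y$,
and these can be prescribed freely. Restriction is thus an isomorphism of
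complexes
\begin{equation}\label{shapiro}
C^n\simeq\Hom_\lf(\Lambda^n\ub,\Tc)
=(\Lambda^n\ub^*\otimes\Der_kF)^\lf\oplus(\Lambda^n\ub^*\otimes\uf\otimes F)^\lf ,
\end{equation}
where the middle term carries the differential of $\ub$.

Let $C_\mu$ be the part of \eqref{shapiro} in which the finite dimensional factor,
$\Lambda^n\ub^*$ or $\Lambda^n\ub^*\otimes\uf$, has weight $\mu\in\Gamma$. This grading
is compatible with $d$ and with the bracket. To see this, let $\af_L$ act on
$\Rc=k[U]\otimes F$ through the second factor alone. This action commutes with
$\tau_0(\gf)$, since it comes from the action of the center of $L$ on the fibers of
$G\times_{\overline Q}Y$. It therefore induces derivations of $C$, and by
$\af_L$-invariance of the cochains, $C_\mu$ is their eigenspace of weight $-\mu$.

We have $C^0_+=(\uf\otimes F)^\lf$, the space of $L$-equivariant rational maps
$Y\to\uf$. The birational automorphisms of $U\times Y$ over $Y$ which commute with
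$Q$ are the maps $(u,y)\mapsto(u\gamma(y),y)$ with $\gamma:Y\to U$ rational and
$L$-equivariant. They form the group $\exp C^0_+$, which acts on $C^1$ by
$\tau_0+e^ZT=e^{\ad Z}\circ(\tau_0+T)$.

\begin{lemma}\label{axioms2}
Properties {\rm(a)--(d)} of Lemma \ref{axioms} hold for this complex. Localization
at $J$ is truncation to $J$, and it is compatible with curvature and with the group
actions.
\end{lemma}

\begin{proof}
Properties (a) and (c) follow from the grading, and (b) follows from the Bianchi
identity $dR(T)=-[T,R(T)]$.

Let $D$ be a finite dimensional complex of semisimple $\lf$-modules. It is a direct
sum of its cohomology and an equivariantly contractible complex. Hence
$H^i((D\otimes V)^\lf)=(H^i(D)\otimes V)^\lf$ for every $\lf$-module $V$. By
\eqref{sequence} and \eqref{shapiro}, $C_\mu$ is an extension of two complexes of this
form, in which $D$ is the part of weight $\mu$ of the cochain complex of $\ub$ with
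coefficients in $k$ and in $\gf/\qb$, respectively. The assertions of (d) about
$H^1$ and $H^2$ now follow from Lemma \ref{support}.

Let $Z\in C^0_\mu$ with $\mu\neq0$ and $dZ=0$. For $X\in\ub_{-\mu}$, the value $dZ(X)$
is the derivation of $F$ defined by $[X,Z]\in F\otimes\lf$. Thus
$[F\otimes\ub_{-\mu},Z]\subset\sfr_F$. On the other hand $Z$ is $\lf$-invariant in
$F\otimes\uf$. Taking an $F$-linear combination of the invariance relations which
acts trivially on $F$, we obtain $[\sfr_F,Z]=0$. Lemma \ref{free}, applied over
$F$, gives $Z=0$.

Finally, the values of a cochain on arguments from $\lf_J$ commute with $\uf^J$,
because $[\uf^J,\lf_J]\subset\qf$. They therefore preserve $\Rc^{U^J}$, and
restriction is a homomorphism from $C$ to the differential graded Lie algebra
attached to $L_J$. In terms of \eqref{shapiro} it restricts the arguments to
$\ub_J$ and projects $\uf$ to $\uf_J$. This is truncation to $J$.
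\end{proof}

\subsection{Integration}

We use Weil's theorem \cite{Weil} that a birational action of a connected
algebraic group becomes regular on a suitable birational model.

\begin{proposition}\label{integrate}
Assume that the general stabilizers of $L$ on $Y$ are reductive. Let $\tau$ be an
infinitesimal action whose localization at each node $\alpha$ comes from a
birational action of $L_{\{\alpha\}}$. Then $\tau$ comes from a birational action
of $G$.
\end{proposition}

\begin{proof}
Let $\omega_U$ be an invariant volume form on $U$, let $\omega_Y$ be a non-zero
rational volume form on $Y$, and put $\omega=\omega_U\wedge\omega_Y$. For $X\in\gf$
let $\dv(X)\in E$ be the divergence of $\tau(X)$ with respect to $\omega$.

\smallskip
\emph{Step 1. The field $E$ is generated by $F$, $\tau(\gf)F$ and $\dv(\gf)$.}
This is the moment map argument behind the local structure theorem
\cite{BLV,KK}. For $X\in\lf$ we have
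$$\dv(X)=\pm\tr(\ad X|_\uf)+\dv_Y(X),$$
where $\dv_Y$ is the divergence on $Y$. If $X$ fixes a general geometric point $y$,
then $\dv_Y(X)(y)$ is, up to sign, the trace of $X$ on $T_yY$. The trace on the
tangent space of the orbit is zero, because $L$ and the stabilizer are reductive.
The action on the normal space is trivial, because the conormal space of a general
orbit is spanned by differentials of rational invariants. Hence the $F$-linear
extension of $\dv_Y$ vanishes on $\sfr_F$. By the definition of $\sfr_F$, there are
$a_i,f_i\in F$ with $\dv_Y(X)=\sum a_i\,\tau(X)f_i$ for all $X\in\lf$. Put
$$\Phi(X)=\dv(X)-\sum a_i\,\tau(X)f_i\qquad(X\in\gf).$$
Since $\omega$, $a_i$ and $f_i$ are $U$-invariant, $\Phi$ is a $U$-equivariant
rational map from $U\times Y$ to $\gf^*$. For $X\in\qf$ we have
$\Phi(X)=\pm\tr(\ad X|_\uf)$. Identify $\gf^*$ with $\gf$ by a non-degenerate
invariant form which extends the Killing form of $[\gf,\gf]$. Then $\Phi$ takes values
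in $\lambda+\uf$, where $\lambda$ is a central element of $\lf$ with centralizer $\lf$.
The group $U$ acts simply transitively on $\lambda+\uf$. Hence
$(\Phi,\operatorname{pr}_Y)$ is birational onto $(\lambda+\uf)\times Y$, which proves
the claim.

\smallskip
\emph{Step 2. Let $\alpha$ be a node and let $X\in\lf_{\{\alpha\}}$ be nilpotent. Then
$\tau(X)$ comes from a birational action of the additive group.}
Consider the formal flow $e^{t\tau(X)}:E\to E[[t]]$. Let $E_X\subset E$ be the
subfield of elements whose image is a rational function of $t$. For $X'\in\gf$ we have
\begin{equation}\label{intertwine}
e^{t\tau(X)}\,\tau(X')=\tau(e^{t\ad X}X')\,e^{t\tau(X)} ,
\end{equation}
and $e^{t\ad X}X'$ is polynomial in $t$. Hence $E_X$ is stable under $\tau(\gf)$. By
hypothesis it contains $E_\alpha:=k(U_{\{\alpha\}}\times Y)$, and so it contains $F$
and $\tau(\gf)F$.

Contract $\omega$ with the vector fields of a basis of $\uf^{\{\alpha\}}$. The result
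is the pull-back of the form $\omega_{U_{\{\alpha\}}}\wedge\omega_Y$, up to a constant.
Since $\ad X$ has trace zero on $\uf^{\{\alpha\}}$, the contraction commutes with the
Lie derivative along $\tau(X)$. Thus $\dv(X)$ is also the divergence of the
localized vector field. It follows that $e^{t\tau(X)}\omega=j\,\omega$, where $j$ is
the Jacobian of the localized flow, so that $j\in E_\alpha(t)$. Now apply
\eqref{intertwine} to $\omega$, with vector fields acting by Lie derivatives, and
put $X'_t=e^{t\ad X}X'$. We obtain
$$e^{t\tau(X)}\dv(X')=\dv(X'_t)+j^{-1}\,\tau(X'_t)j\ \in E(t).$$
Hence $\dv(\gf)\subset E_X$, and $E_X=E$ by Step 1. The formal flow is therefore a
rational map. It satisfies the group law, since it does so formally.

\smallskip
\emph{Step 3.} Consider the elements $g\in G(k)$ for which there exists a
$k$-automorphism $\gamma$ of $E$ with
$$\gamma\,\tau(X')\,\gamma^{-1}=\tau(\Ad(g)X')\qquad(X'\in\gf).$$
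They form a group which contains $Q(k)$. By Step 2, Weil's theorem and
\eqref{intertwine}, it contains $\exp X$ for every nilpotent
$X\in\lf_{\{\alpha\}}$. Each simple reflection of the restricted Weyl group is
represented by a product of three exponentials of root vectors for the
corresponding simple root and its negative. Hence our group contains an element
which conjugates the unipotent radical $N$ of a minimal parabolic subgroup in $Q$
to the opposite group $\overline N$. Since $N$ acts birationally, the restriction of
$\tau$ to $\ub\subset\overline\nf$ comes from a birational action of $\overline U$.

The multiplication map $\overline U\times Q\to G$ is an open immersion. Composing the
actions of $Q$ and of $\overline U$ thus gives a rational map
$G\times(U\times Y)\to U\times Y$. Its Taylor expansion at $1\in G$ is the action of
the formal group of $G$ defined by $\tau$. Hence it satisfies the group law, and it
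is the required birational action.
\end{proof}

\section{Proofs}

It remains to put the pieces together.

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{normal}, applied to each $\lf_J$, the set $\Mc_J(\sfr)$ is identified
with the set of flat normal elements of $\bigoplus_{\mu\in\Gamma_J}C^1_\mu$. By Lemma
\ref{truncation}, the localization maps become truncations. Assertions (1) and (2)
are therefore the two parts of Proposition \ref{glue}.

For (3) we use the basic facts on algebraic Lie algebras in \cite[\S7]{Borel}. If
$\hf$ is algebraic, then so are $\hf\cap\qf_J$ and its image $\hf_J$. Conversely,
assume that $\hf_{\{\alpha\}}$ is algebraic for every node $\alpha$. We may assume
$\Delta\neq\emptyset$, for otherwise $\qf=\gf$ and $\sfr$ is the sum of $\lf_n$ and a
subalgebra of a compact ideal; in this degenerate case there are no nodes and the
condition is to be read as a condition on $\hf_\emptyset=\sfr=\hf$.

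Let $\jf$ be the algebraic hull of $\hf=\hf_T$. It normalizes $\hf$. An element
$Z\in\jf\cap\uf$ satisfies $[Z,\sfr]\subset\hf\cap\uf=0$. Hence $Z\in C^0_+$ and
$e^ZT=T$, so that $Z=0$ by Lemma \ref{normal}. It follows that the projection to
$\lf_{\{\alpha\}}$ is injective on the algebraic hull of $\hf\cap\qf_{\{\alpha\}}$. The
image of this hull is the hull of $\hf_{\{\alpha\}}$, that is, $\hf_{\{\alpha\}}$ itself.
By comparing dimensions we see that $\hf\cap\qf_{\{\alpha\}}$ is algebraic.

The Lie algebra $\ub$ is generated by the spaces $\ub_{-\alpha}$, $\alpha\in\Delta$, and
$X$ is the component of lowest weight of $X+TX$ for every weight vector $X\in\ub$.
Hence the algebraic subalgebras $\hf\cap\qf_{\{\alpha\}}$ generate $\hf$, and $\hf$ is
algebraic.\qed

\subsection{Proof of Theorem \ref{main2}}

For $i=1,2$ choose graded decompositions
$$C^i=dC^{i-1}\oplus\Hc^i\oplus D^i ,$$
in which the first two summands make up the cocycles. We take
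$N_\mu=\Hc^1_\mu\oplus D^1_\mu$. Then $\Hc^i\simeq H^i(\ub,\gf/\hf_0)^\sfr$, and $d$ maps
$D^1$ isomorphically onto $dC^1$.

Let $x\in\Hc^1$. By (a) and induction on $\mu$, there is a unique $T(x)\in x+D^1$ for
which $R(T(x))$ has no component in $dC^1$. Let $o(x)$ be the component of $R(T(x))$
in $\Hc^2$. Then $o(x)_\mu$ is a polynomial in the $x_\nu$ with $\nu<\mu$.

Every flat normal element is of the form $T(x)$ with $o(x)=0$. Conversely, let
$o(x)=0$, and suppose that $\mu$ is minimal with $R(T(x))_\mu\ne0$. By (b) this
component is a cocycle, and it lies in $D^2$, which is impossible. Hence $T(x)$ is
flat. Thus $\Mc(\sfr)$ is in bijection with the zero set of $o$. By (d), the
coordinates $x_\nu$ have $|\nu|\le2$ and the equations $o(x)_\mu=0$ have
$|\mu|\le3$.\qed

\subsection{Proof of Theorem \ref{main3} and Corollary \ref{affine}}

By Lemma \ref{axioms2}, both Lemma \ref{normal} and Proposition \ref{glue} apply to
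the complex of Section \ref{actions}. They give the two assertions of Theorem
\ref{main3} for infinitesimal actions. Injectivity for birational actions follows
at once. A compatible family of birational actions glues to an infinitesimal
action whose localizations at single nodes are birational. By Proposition
\ref{integrate} it comes from a birational action of $G$.

In the situation of Corollary \ref{affine}, the field $k(X)^{U^J}$ is the field of
fractions of $k[X]^{U^J}$, because $X$ is affine and $U^J$ is unipotent. The same
holds for $X'$. Hence $X$ and $X'$ have the same image in $\Mc_J(Y)$ for $|J|\le2$.
By Theorem \ref{main3} there is a $G$-isomorphism $k(X)\simeq k(X')$ which is the
identity on $F$. It carries $k[X]$ to $k[X']$, since each of these algebras is
generated as a $\gf$-module by its $U$-invariants.\qed

\end{document}
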